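\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{lem}[Thm]{Lemma}
\newtheorem{prop}[Thm]{Proposition}
\newtheorem{kor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{koro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[Thm]{Definition}
\newtheorem{bem}[Thm]{Remark}
\newtheorem*{term}{Terminology}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Xan}{X^{\an}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\WS}{\mathcal{W}}
\newcommand{\ZS}{\mathcal{Z}}
\newcommand{\OS}{\mathcal{O}}
\newcommand{\HS}{\mathcal{H}}
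\newcommand{\af}{\mathfrak{a}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[2]{\par\medskip\noindent\underline{\textbf{#1. Step:}} #2\par\smallskip}

\title[Shafarevich convexity for non-archimedean surfaces]{Failure of Shafarevich convexity for non-archimedean surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over every algebraically closed, complete, non-trivially valued non-archimedean field there is a smooth projective surface such that the universal covering of its Berkovich analytification contains an infinite connected chain of projective curves. Consequently, this covering has no plurisubharmonic exhaustion function. This answers the non-archimedean form of Shafarevich's convexity question negatively in all characteristics. Moreover, all analytic functions on the covering are constant, and the surface has no Shafarevich morphism.
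\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Uniformization theory describes a projective variety through its universal covering. Shafarevich asked whether the universal covering of a smooth complex projective variety is always holomorphically convex. Positive answers were given by Katzarkov \cite{Ka} for nilpotent fundamental groups, by Eyssidieux \cite{Ey} in the reductive case, and by Eyssidieux, Katzarkov, Pantev and Ramachandran \cite{EKPR} for linear fundamental groups. The most basic obstruction to convexity is an infinite connected chain of compact curves. Whether such chains occur is closely related to questions of Nori \cite{No}, and Bogomolov and Katzarkov \cite{BK} proposed to construct them from infinite torsion groups. The recent preprint \cite{OAI} gives a counterexample to Shafarevich's question in dimension four whose universal covering contains no compact curve at all.

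The Berkovich analytification of a projective variety over a non-archimedean field is locally contractible \cite{Be99, HL}. It therefore has a universal covering, and the same question can be asked. The universal coverings of Tate curves, of Mumford curves and of the quotients of Drinfeld's spaces are Stein (see \cite{SS} for the last case). For an abelian variety, the universal covering is a torus torsor over an abelian variety with good reduction \cite{BL}. Such a torsor may have only constant analytic functions, for example if it is the complement of the zero section in a non-torsion line bundle of degree zero on an elliptic curve. However, it has a proper tropicalization map to some $\R^r$, and convex exhaustions of $\R^r$ pull back to plurisubharmonic ones. The form of Shafarevich's question that is compatible with these examples is thus the following: \emph{does the universal covering of the analytification of a smooth projective variety always carry a plurisubharmonic exhaustion function?} A weaker question is whether it is at least free of infinite connected chains of projective curves.

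To our knowledge, neither question has been decided over any non-trivially valued field. A complex counterexample does not carry over by base change, since a constant smooth variety over $\CC((t))$ has good reduction and hence a contractible analytification. We answer both questions negatively, in dimension two and in all characteristics.

Let $K$ be an algebraically closed field which is complete for a non-trivial non-archimedean absolute value, and let $R$ be its valuation ring. In Section 2, we give a criterion for a finite \'etale morphism to induce a topological covering of Berkovich spaces. We also recall the plurisubharmonic functions of Gubler and Rabinoff \cite{GR} and those of Chambert-Loir and Ducros \cite{CLD}. Our results hold for both notions, because both kinds of functions are constant on the projective curves that we consider. For the second notion, this uses a theorem of Wanner \cite{Wa}.

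In Section 3, we collect facts about the moduli space $M_{0,6}$ of six points on the projective line, about its coverings of degree prime to the residue characteristic, and about the Golod--Shafarevich inequality.

In Section 4, we carry out the construction. The fundamental group of $M_{0,6}(\CC)$ is a semidirect product of a free group of rank four and a group that is built from free groups of smaller rank. We use this difference of ranks to find an infinite residually finite quotient in which all subgroups with three generators are finite (see Proposition \ref{Prop group}). The groups attached to the boundary divisors become finite in this quotient, and we obtain the following tower.

\begin{thm}\label{Intro tower}
There are a smooth projective $R$-scheme $\WS$ of relative dimension three, an ample effective divisor on $\WS$ whose components are smooth over $R$, and finite \'etale morphisms $\WS_j\to\WS$ of unbounded degree such that the fibers of $\WS_j$ over $R$ are connected and $\WS_j\to\WS$ is trivial over each component of the divisor.
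\end{thm}

We then take a smooth surface in the generic fiber of $\WS$ which is close to this divisor in the non-archimedean sense. Over this surface, the whole tower consists of topological coverings. This gives our main theorem.

\begin{thm}\label{Intro surface}
There are a smooth connected projective surface $X$ over $K$ and a very ample effective divisor on $X$ with the following properties. Its support $\Sigma$ has simple normal crossings, all irreducible components of $\Sigma$ have good reduction, and the image of $\pi_1(\Sigma^{\an})$ in $\pi_1(\Xan)$ is infinite.
\end{thm}

The device of making subgroups with few generators finite is due to Golod \cite{Go}; see \cite{EJ} for a systematic development. Hajir, Maire and Ramakrishna \cite{HMR} add relations of high order in a similar way to force splitting in towers of number fields. We need a version of this device which is invariant under the monodromy of the configuration space. As mentioned above, the idea of relating chains of curves to torsion groups is from \cite{BK}. Our tower can also be read over $\CC$. We claim no priority for its complex consequences, which may overlap with recent work on the complex question.

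In Section 5, we draw the conclusions for the universal covering. The analytification of a curve with good reduction is contractible whatever its genus is, so the components of $\Sigma$ lift to projective curves.

\begin{koro}
The universal covering $Y$ of $\Xan$ contains an infinite connected chain of projective curves. It has no plurisubharmonic exhaustion function, and every analytic function on $Y$ is constant.
\end{koro}

The algebraic counterpart of holomorphic convexity is the existence of a Shafarevich morphism \cite{Ko} (see Definition \ref{Def Sh}). This fails as well.

\begin{koro}
The surface $X$ has no Shafarevich morphism with respect to $\pi_1(\Xan)$.
\end{koro}

\begin{term}
The field $K$ and the ring $R$ are as above. We write $\mathfrak m$ for the maximal ideal of $R$, $\widetilde K$ for the residue field, and $p\geq 0$ for the characteristic of $\widetilde K$. We fix a prime number $\ell\neq p$. A variety over $K$ has \emph{good reduction} if it is the generic fiber of a smooth projective $R$-scheme. The word \emph{covering} and the symbol $\pi_1$ have their topological meaning unless we add the word \'etale. A finite \'etale morphism is \emph{trivial} over a subscheme if its restriction is a disjoint union of copies of that subscheme. For subgroups $H_1,\dots,H_m$ of a group, $H_1\cdots H_m$ denotes the set of products $h_1\cdots h_m$ with $h_i\in H_i$.
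\end{term}

\section{Preliminaries on coverings and plurisubharmonic functions}

This section contains the analytic input. We first explain how topological coverings arise from models, and then we study plurisubharmonic functions along projective curves.

\begin{prop}\label{Prop topology}
Let $X$ be a connected projective scheme over $K$.
\begin{enumerate}
\item The space $\Xan$ is compact, Hausdorff, path connected and locally contractible.
\item If $X$ has good reduction, then $\Xan$ is contractible.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), see \cite[Theorems 3.2.1 \& 3.4.8]{Be90} and \cite[Theorem 14.4.1]{HL}. In (ii), the space $\Xan$ deformation retracts onto the skeleton of a smooth model by \cite[Theorem 5.2]{Be99}, and this skeleton is a point.
\end{proof}

\begin{defn}
By Proposition \ref{Prop topology}, there is a universal covering $q\colon Y\to\Xan$. We give $Y$ the structure of a $K$-analytic space for which $q$ is a local isomorphism. An \emph{infinite chain of projective curves} in $Y$ is a connected subset which is the union of an infinite, locally finite family of distinct closed analytic subspaces, each isomorphic to the analytification of an integral projective curve.
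\end{defn}

\begin{lem}\label{Lem covering}
Let $\WS$ be a projective $R$-scheme, and let $\WS'\to\WS$ be a finite \'etale morphism of degree $d$ which is trivial over each of the closed subschemes $\ZS_1,\dots,\ZS_m$ of $\WS$. Let $X$ be a closed subscheme of $\WS_K$ such that the reduction of every point of $\Xan$ lies in $\bigcup_i\ZS_i$, and put $X':=X\times_{\WS}\WS'$. Then $(X')^{\an}\to\Xan$ is a covering with $d$ sheets.
\end{lem}

\begin{proof}
Let $x\in\Xan$, and let $\HS(x)^\circ$ be the valuation ring of its completed residue field $\HS(x)$. By properness, $x$ extends to a morphism $\Spec\HS(x)^\circ\to\WS$. The closed point is mapped to the reduction of $x$, and so to some $\ZS_i$. Hence the pullback of $\WS'$ is a finite \'etale $\HS(x)^\circ$-scheme which is trivial over the residue field. Since $\HS(x)^\circ$ is henselian, this pullback is trivial. In particular, $X'\to X$ becomes trivial over $\HS(x)$.

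By \cite[Theorem 3.4.1]{Be93}, the finite \'etale morphisms to the germ $(\Xan,x)$ form a category equivalent to that of finite \'etale $\HS(x)$-schemes. Thus $(X')^{\an}\to\Xan$ is trivial over an open neighborhood of $x$.
\end{proof}

We use subharmonic functions on smooth curves in the sense of Thuillier \cite[\S 3.1]{Th}, and we count the constant $-\infty$ among them. We also use the smooth forms and the operators $d'$ and $d''$ from \cite{CLD}.

\begin{defn}\label{Def psh}
Let $Y$ be a covering of the analytification of a smooth projective surface. We call a function $f\colon Y\to[-\infty,\infty)$ \emph{plurisubharmonic}, or \emph{psh}, if it satisfies at least one of the following conditions.
\begin{enumerate}[label=(\alph*)]
\item It is classically psh in the sense of \cite{GR}. We only use that $f$ is then upper semi-continuous and subharmonic on every smooth analytic curve in $Y$.
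\item It is psh in the sense of \cite[D\'efinition 5.5.1]{CLD}, i.e.~$f$ is real-valued and continuous, and $\int_Y f\,d'd''\eta\geq0$ for every positive smooth $(1,1)$-form $\eta$ with compact support.
\end{enumerate}
We call $f$ an \emph{exhaustion function} if $\{f<c\}$ is relatively compact for every $c\in\R$.
\end{defn}

\begin{prop}\label{Prop constant}
Let $X$ be a smooth projective surface over $K$, let $q\colon Y\to\Xan$ be a covering, and let $C\subset X$ be a smooth connected projective curve. Let $E$ be a connected component of $q^{-1}(C^{\an})$ which is mapped isomorphically onto $C^{\an}$. Then every psh function $f$ on $Y$ is constant on $E$.
\end{prop}

\begin{proof}
Since $E$ is compact and connected, the maximum principle \cite[\S 3.1]{Th} reduces us to showing that $f|_E$ is subharmonic. This is clear in case (a) of Definition \ref{Def psh}, so we assume (b).

By \cite[Theorem 4.7]{Wa}, a continuous function on an open subset of $C^{\an}$ is subharmonic if its $d'd''$ is a positive current. The problem is local on $E$. We therefore work in an open set $V\subset Y$ which $q$ identifies with an open subset of $\Xan$, and on which $E$ is the divisor of a local equation $h$ of $C$. We have to show that
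\begin{equation}\label{Eq goal}
\int_{E}f\,d'd''g_0\geq 0
\end{equation}
for every smooth function $g_0\geq0$ on $E\cap V$ with compact support.

Choose a smooth convex function $\theta\colon\R\to\R$ with $\theta(u)=0$ for $u\leq-1$ and $\theta(u)=u$ for $u\geq1$. The function $v_n:=\theta(\log|h|+n)-n$ is constant near $E\cap V$, and so it is smooth on $V$. The form $\omega_n:=d'd''v_n$ is positive, closed under $d'$ and $d''$, and supported in $\{\log|h|\leq 1-n\}$.

Let $\eta$ be a smooth $(1,1)$-form with compact support in $V$. The support of the $(2,2)$-form $d'd''\eta$ is compact, and it does not meet the curve $E$ \cite[Lemme 3.2.5]{CLD}. Hence $v_n=\log|h|$ near this support for large $n$. For these $n$, the theorem of Stokes and the Poincar\'e--Lelong formula \cite[Th\'eor\`eme 4.6.5]{CLD} give
\[
\int_V\omega_n\wedge\eta=\int_V v_n\,d'd''\eta=\int_V\log|h|\,d'd''\eta=\int_E\eta .
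\]
If $\eta$ is positive, then the $\omega_n\wedge\eta$ are positive measures of bounded mass on a fixed compact set. We apply the last identity to the products of $\eta$ with smooth functions, and we approximate $f$ uniformly on this compact set by smooth functions \cite[Proposition 3.3.5]{CLD}. This yields
\begin{equation}\label{Eq limit}
\lim_{n\to\infty}\int_V f\,\omega_n\wedge\eta=\int_E f\,\eta .
\end{equation}
For a smooth function $g$ with compact support in $V$, the form $d'd''g$ is a difference of positive forms \cite[Lemme 5.3.3]{CLD}. After multiplication by a cut-off function, these forms have compact support. So \eqref{Eq limit} holds for $\eta=d'd''g$.

Suppose in addition that $g\geq0$ in a neighborhood of $E\cap V$. Then $|h|$ has a positive lower bound on the compact closure of $\{g<0\}$, so $g\omega_n$ is a positive form for large $n$. Hence
\begin{equation}\label{Eq positive}
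\int_E f\,d'd''g=\lim_{n\to\infty}\int_V f\,d'd''(g\omega_n)\geq0 .
\end{equation}

Finally, invertible functions on $E$ extend locally to invertible functions on $V$. By a partition of unity, $g_0$ is therefore the restriction of a smooth function $g_1$ with compact support in $V$. Let $\chi\geq0$ be smooth with compact support in $V$ and equal to $1$ on the support of $g_1$. For every $\varepsilon>0$, the function $g:=g_1+\varepsilon\chi$ is non-negative near $E\cap V$. Letting $\varepsilon\to0$ in \eqref{Eq positive}, we get \eqref{Eq goal}.
\end{proof}

\section{Preliminaries on the moduli space of six points and on Golod--Shafarevich algebras}

In this section, $M:=M_{0,6}$ is the moduli scheme over $\Z$ of six distinct ordered points on the projective line, and $\Mbar$ is its compactification by stable curves. We describe the boundary and the fundamental group of $M$. Afterwards we recall how its coverings specialize, and we state the Golod--Shafarevich inequality in the form that we need.

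\begin{prop}\label{Prop moduli}
The scheme $\Mbar$ is smooth and projective over $\Z$, with geometrically connected fibers of dimension three. The boundary $\Mbar\setminus M$ is a relative divisor with simple normal crossings, and the following holds.
\begin{enumerate}
\item Let $D$ be a boundary component, and let $D^\circ$ be the complement in $D$ of the other components. Then $D^\circ$ is isomorphic to $M_{0,5}$ or to $M_{0,4}\times M_{0,4}$.
\item The boundary is the support of a relatively ample effective divisor.
\item If distinct boundary components $D_1,\dots,D_r$ have a common point, then there are invertible functions $y_1,\dots,y_r$ on $M$ with $\ord_{D_i}(y_j)=\delta_{ij}$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first assertions and for (i), see \cite{Kn} and \cite{Ke}. The boundary components correspond to the partitions of $\{1,\dots,6\}$ into two sets with at least two elements.

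Every choice of four of the points gives a cross-ratio $\Mbar\to\Mbar_{0,4}=\PB^1$, and the cross-ratios together embed $\Mbar$ into a product of projective lines \cite{GHP}. The points $0,1,\infty$ correspond to the three ways of dividing the four indices into two pairs. The pullback of such a point is the sum of the boundary components whose partition induces this division \cite{Ke}. The sum of all these pullbacks is a divisor as in (ii).

In (iii), the components $D_1,\dots,D_r$ correspond to some of the inner edges of a trivalent tree with six leaves. Four branches of the tree are attached to the two ends of the edge of $D_j$, and we choose one leaf in each of them. This edge divides the four leaves into two pairs, and no other edge does so. The cross-ratio of these four points which vanishes on $D_j$ is the required function $y_j$.
\end{proof}

\begin{defn}
We put $\Pi:=\pi_1(M(\CC))$. For a boundary component $D$, we fix a tubular neighborhood $N_D$ of $D^\circ(\CC)$ in the manifold $M(\CC)\cup D^\circ(\CC)$, and we put $N_D^*:=N_D\cap M(\CC)$. The image of $\pi_1(N^*_D)$ in $\Pi$ is called the \emph{boundary group} $H_D$. It contains the class $\gamma_D$ of a small loop around $D$, called the \emph{meridian}. Both are defined up to conjugation.
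\end{defn}

\begin{prop}\label{Prop structure}
\begin{enumerate}
\item We have $\Pi=F\rtimes B$, where $F$ is free of rank four and $B$ acts trivially on $F/[F,F]$.
\item We have $B=B_1B_2$ for subgroups $B_1,B_2$ with at most three generators each.
\item Every boundary group is of the form $H_0H_1H_2$ for subgroups $H_0,H_1,H_2$ with at most three generators each.
\end{enumerate}
\end{prop}

\begin{proof}
We normalize the six points as $\infty,0,1,x,y,z$. Forgetting $z$ defines a locally trivial fibration $M(\CC)\to M_{0,5}(\CC)$ with fiber $\CC\setminus\{0,1,x,y\}$ \cite{FN}. It has the continuous section $z=2+|x|+|y|$. Hence $\Pi=F\rtimes B$, where $F$ is the fundamental group of the fiber and $B\simeq\pi_1(M_{0,5}(\CC))$. The winding numbers of the invertible functions $z$, $z-1$, $z-x$, $z-y$ define a homomorphism $\Pi\to\Z^4$ which induces an isomorphism $F/[F,F]\simeq\Z^4$. So conjugation acts trivially on $F/[F,F]$, which proves (i).

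In the same way, $B$ is a semidirect product of free groups of ranks three and two. This proves (ii).

The group $\pi_1(M_{0,4}(\CC))$ is free of rank two. By (ii) and Proposition \ref{Prop moduli}(i), the group $\pi_1(D^\circ(\CC))$ is thus a product of two subgroups with at most three generators. The homomorphism $\pi_1(N_D^*)\to\pi_1(D^\circ(\CC))$ is surjective, and its kernel is generated by the meridian. We get (iii) by letting $H_0$ be generated by $\gamma_D$, and $H_1,H_2$ by lifts of the generators of the two subgroups.
\end{proof}

Let $\Lambda\subset\overline{\Q}\subset\CC$ be a strict henselization of $\Z_{(p)}$. For $p=0$, this means $\Lambda=\overline{\Q}$. Since $R$ is strictly henselian, we can fix a local homomorphism $\Lambda\to R$. We write $\pi_1^{\ell}$ for the maximal pro-$\ell$ quotient of the \'etale fundamental group.

\begin{prop}\label{Prop SGA}
\begin{enumerate}
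\item Base change to $\CC$ identifies $\pi_1^\ell(M_\Lambda)$ with the pro-$\ell$ completion of $\Pi$.
\item Let $O$ be a strictly henselian regular local ring in which $\ell$ is invertible, and let $t_1,\dots,t_r$ be part of a regular system of parameters. Then the extraction of roots of the $t_i$ identifies $\pi_1^\ell(\Spec O[1/(t_1\cdots t_r)])$ with $\Z_\ell(1)^r$.
\item A connected smooth projective $\Lambda$-scheme has geometrically connected fibers.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (i) combines Riemann's existence theorem with Grothendieck's specialization theorem for the complement of a relative normal crossing divisor in a smooth proper scheme \cite[XII, 5.1 \& XIII, 2.9--2.10]{SGA}. Assertion (ii) is Abhyankar's lemma \cite[XIII, 5.3]{SGA}. In (iii), the Stein factorization is finite \'etale over $\Lambda$ \cite[X, 1.2]{SGA}, and hence trivial.
\end{proof}

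\begin{defn}
Let $A:=\F_\ell\langle\!\langle u_1,\dots,u_4\rangle\!\rangle$ be the algebra of power series in four non-commuting variables. It carries the topology defined by the powers of the ideal $I$ of series without constant term. The \emph{order} $\ord(a)$ of $a\in A$ is the supremum of all $k$ with $a\in I^k$. We fix
\[
t:=\tfrac27,\qquad\text{so that}\qquad 3t=\tfrac67\quad\text{and}\quad 4t-1=\tfrac17 .
\]
The \emph{weight} of a countable family $(r_\alpha)$ in $A$ is $\sum_\alpha t^{\ord(r_\alpha)}$, where $t^\infty:=0$.
\end{defn}

The next statement is the theorem of Golod and Shafarevich \cite{GS} in the form given by Vinberg \cite{Vi}. We include the standard proof.

\begin{prop}\label{Prop GS}
Let $\af$ be the closed two-sided ideal of $A$ generated by a family $(r_\alpha)$ in $I$ of weight less than $4t-1$. Then $A/\af$ is infinite.
\end{prop}

\begin{proof}
We may assume that all $r_\alpha$ are non-zero. Put $d_\alpha:=\ord(r_\alpha)$. Since the weight is finite, only finitely many $d_\alpha$ lie below any given bound. Let $A_k:=A/(\af+I^k)$ and $c_k:=\dim A_k$, with $A_k=0$ for $k\leq0$. Every element of $I$ has a unique expression $\sum_ia_iu_i$, and we write $r_\alpha=\sum_ir_{\alpha i}u_i$. For $k\geq1$, consider the sequence
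\[
\bigoplus_\alpha A_{k-d_\alpha}\longrightarrow (A_{k-1})^4\longrightarrow A_k\longrightarrow\F_\ell\longrightarrow0
\]
whose first two maps are $(a_\alpha)\mapsto(\sum_\alpha a_\alpha r_{\alpha i})_i$ and $(a_i)\mapsto\sum_i a_iu_i$. It is exact, because every element of $\af+I^k$ is a finite sum $\sum_\alpha a_\alpha r_\alpha+\sum_ia_i'u_i$ with $a_i'\in\af+I^{k-1}$. Hence
\[
c_k-4c_{k-1}+\sum_\alpha c_{k-d_\alpha}\geq1 .
\]
If $A/\af$ were finite, the $c_k$ would be bounded. Multiplying by $t^k$ and summing over $k\geq1$, we would get
\[
\Big(1-4t+\sum_\alpha t^{d_\alpha}\Big)\sum_{k\geq1}c_kt^k>0 .
\]
This is impossible, as the first factor is negative.
\end{proof}

\section{Construction of the surface}

In this section, we prove Theorems \ref{Intro tower} and \ref{Intro surface}. We pass from a quotient of $\Pi$ to a tower of threefolds, and from there to a surface.

\subsection{The group $\Pi$ has an infinite quotient in which all subgroups with three generators are finite}
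Golod \cite{Go} constructed such a quotient of the free group $F$. To extend his construction to $\Pi$, we need an ideal of relations which is stable under $B$. The factorization $B=B_1B_2$ shows that passing to a $B$-stable ideal increases the weight only by a bounded factor.

\begin{prop}\label{Prop group}
There is a surjective homomorphism $\varphi\colon\Pi\to G$ such that
\begin{enumerate}
\item $G$ is infinite;
\item $G$ has a decreasing sequence of normal subgroups of $\ell$-power index with trivial intersection;
\item every subgroup of $G$ with at most three generators is finite.
\end{enumerate}
In particular, $\varphi(H_D)$ is finite for every boundary component $D$.
\end{prop}

\begin{proof}
The last assertion follows from (iii) and Proposition \ref{Prop structure}(iii). We construct $G$ as a group of linear automorphisms of a quotient of $A$.

\step{1}{Define a linear action of $\Pi$ on $A$.}

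Let $\xi_1,\dots,\xi_4$ be a basis of $F$, and let $\mu\colon F\to 1+I$ be the homomorphism with $\mu(\xi_i)=1+u_i$. An element $b\in B$ acts on $A$ by the continuous algebra automorphism with $b(u_i)=\mu(b\xi_ib^{-1})-1$. Then $b(\mu(f))=\mu(bfb^{-1})$ for all $f\in F$. It follows that
\[
(fb)\cdot a:=\mu(f)\,b(a)\qquad(f\in F,\ b\in B,\ a\in A)
\]
defines an action of $\Pi=F\rtimes B$ on $A$ by continuous $\F_\ell$-linear maps. As $B$ acts trivially on $F/[F,F]$, we have $b(u_i)\equiv u_i$ modulo $I^2$. Together with $\mu(f)\in1+I$, this gives
\begin{equation}\label{Eq unipotent}
(g-1)\cdot I^k\subset I^{k+1}\qquad\text{for all } g\in\Pi\text{ and }k\geq0 .
\end{equation}

For a triple $h=(h_1,h_2,h_3)$ in $\Pi$ and a word $w=i_1\cdots i_m$ of length $|w|=m\geq0$ in the letters $1,2,3$, we define the operator
\[
h_w:=(h_{i_1}-1)\cdots(h_{i_m}-1)
\]
on $A$. By \eqref{Eq unipotent}, we have $\ord(h_w a)\geq|w|+\ord(a)$. So for $a\in A$ and $L\geq0$,
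\begin{equation}\label{Eq weight}
\sum_{|w|\geq L}t^{\ord(h_wa)}\leq t^{\ord(a)}\sum_{m\geq L}(3t)^m=7\,(6/7)^L\,t^{\ord(a)} .
\end{equation}
Let $T(h,a)$ be the closed linear span of all $h_wa$. It is stable under $h_i-1$. Hence it is stable under $h_i$ and under $h_i^{-1}=\sum_{n\geq0}(1-h_i)^n$. Therefore $T(h,a)$ contains the orbit of $a$ under the subgroup generated by $h$.

\step{2}{Choose a $\Pi$-stable ideal $\af$ such that $A/\af$ is infinite.}

The group $\Pi$ is countable, so we can list all its triples as $h^{(1)},h^{(2)},\dots$. Choose integers $L_n\geq1$ with
\[
49\cdot35\cdot\sum_{n\geq1}(6/7)^{L_n}<\tfrac17 .
\]
Let $S$ be the family of all elements $h^{(n)}_wa$ with $n\geq1$, $|w|\geq L_n$ and $a\in\{1,u_1,\dots,u_4\}$. It lies in $I$. By \eqref{Eq weight}, its weight is at most $35\sum_n(6/7)^{L_n}$.

Let $\beta$ and $\beta'$ be triples generating $B_1$ and $B_2$. Let $\af$ be the closed two-sided ideal generated by the family of all elements
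\[
\beta_w\beta'_{w'}r\qquad(r\in S,\ w,w'\text{ arbitrary words}).
\]
Applying \eqref{Eq weight} twice with $L=0$, we see that the weight of this family is at most $49$ times the weight of $S$. This is less than $1/7=4t-1$, so $A/\af$ is infinite by Proposition \ref{Prop GS}.

Each element $\beta_w\beta'_{w'}r$ is a linear combination of elements of the orbit $Br$. Conversely, Step 1 shows that $Br=B_1B_2r$ lies in the closed span of the elements $\beta_w\beta'_{w'}r$. So $\af$ is also the closed two-sided ideal generated by the $B$-orbits of the elements of $S$. Since $B$ acts by algebra automorphisms and $F$ acts by left multiplication, $\af$ is stable under $\Pi$.

We let $G$ be the image of $\Pi$ in the group of linear automorphisms of $A/\af$.

\step{3}{Show that $G$ has the three properties.}

The orbit of $1$ in $A/\af$ is the image of $\mu(F)$. Its linear span contains the images of all polynomials in the $u_i$, and so it is dense in the Hausdorff space $A/\af$. If $G$ were finite, then this span, and with it $A/\af$, would be finite. This proves (i).

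By \eqref{Eq unipotent}, the group $G$ acts on the finite vector space $A/(\af+I^k)$ through a group of unipotent matrices, which is a finite $\ell$-group. The kernels of these actions decrease. They have trivial intersection, because $\af$ is closed. This proves (ii).

Let $H\subset\Pi$ be generated by the triple $h^{(n)}$, and let $a\in\{1,u_1,\dots,u_4\}$. As $S\subset\af$, the image of $T(h^{(n)},a)$ in $A/\af$ is spanned by the finitely many elements $h^{(n)}_wa$ with $|w|<L_n$. So the $H$-orbit of $a$ in $A/\af$ is finite. Hence a subgroup of finite index in $H$ fixes the classes of $1,u_1,\dots,u_4$. If $fb$ lies in this subgroup, then $\mu(f)\equiv1$, and therefore also $b(u_i)\equiv u_i$, modulo $\af$. The continuous algebra automorphism $b$ is then the identity on $A/\af$, and so is $fb$. Thus $\varphi(H)$ is finite, which proves (iii).
\end{proof}

\subsection{An infinite \'etale tower is trivial over the components of an ample divisor}
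We now translate Proposition \ref{Prop group} into geometry. The following is a more precise form of Theorem \ref{Intro tower}. We denote the homogeneous coordinates of $\PB^N$ by $x_0,\dots,x_N$.

\begin{Thm}\label{Thm tower}
There are a smooth closed $R$-subscheme $\WS\subset\PB^N_R$ of relative dimension three and finite \'etale morphisms $\WS_j\to\WS$ of degrees $d_j\to\infty$ with the following properties.
\begin{enumerate}
\item The fibers of $\WS$ and of all $\WS_j$ over $R$ are connected.
\item The divisor of $x_0$ on $\WS$ is $\sum_{i=1}^m a_i\ZS_i$ with $a_i\geq1$, where $\bigcup_i\ZS_i$ is a relative divisor with simple normal crossings and each $\ZS_i$ is smooth over $R$ with connected fibers.
\item The morphism $\WS_j\to\WS$ is trivial over $\ZS_i$ for all $i$ and $j$.
\end{enumerate}
\end{Thm}

\begin{proof}
We divide the proof into several steps.

\step{0}{Strategy of the proof.}

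We construct all objects over $\Lambda$, with geometrically connected fibers, and then change the base to $R$. The $\WS_j$ will be ramified Galois covers of $\Mbar_\Lambda$ which all have the same ramification along the boundary. This makes them \'etale over $\WS:=\WS_0$. Property (iii) will come from the finiteness of the groups $\varphi(H_D)$.

\step{1}{Choose subgroups $\Pi_j$ of $\Pi$.}

There are finitely many boundary components. By Proposition \ref{Prop group}, we can choose normal subgroups $G_0\supset G_1\supset\cdots$ of $\ell$-power index in $G$ with $[G:G_j]\to\infty$ and $G_0\cap\varphi(H_D)=\{1\}$ for all $D$. Then $\varphi(H_D)$ embeds into the $\ell$-group $G/G_0$. So there is a power $e$ of $\ell$ with $\varphi(\gamma_D)^e=1$ for all $D$. We put
\[
\Pi_j:=\varphi^{-1}(G_j)\cap\ker\big(\Pi\to H_1(M(\CC),\Z/e\Z)\big).
\]
These are normal subgroups of $\ell$-power index in $\Pi$, and $d_j:=[\Pi_0:\Pi_j]$ tends to infinity. An element of $\Pi_0$ which is conjugate to an element of $H_D$ lies in $\ker\varphi$. Hence
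\begin{equation}\label{Eq boundary}
\Pi_0\cap gH_Dg^{-1}\subset\Pi_j\qquad\text{for all }g\in\Pi,\text{ all }D\text{ and all }j .
\end{equation}

Let $z\in\Mbar(\CC)$ lie on exactly the boundary components $D_1,\dots,D_r$. The fundamental group of the intersection of $M(\CC)$ with a small polydisc around $z$ is $\Z^r$, with the meridians as a basis. We claim that
\begin{equation}\label{Eq inertia}
\ker(\Z^r\to\Pi/\Pi_j)=e\Z^r\qquad\text{for all }j .
\end{equation}
The kernel contains $e\Z^r$ by the choice of $e$. Conversely, take the function $y_i$ from Proposition \ref{Prop moduli}(iii). Its winding number is a homomorphism $\Pi\to\Z$ which maps $\Pi_j$ into $e\Z$ and induces the $i$-th coordinate on $\Z^r$. This proves the claim.

\step{2}{Construct the $\WS_j$ and determine their local structure.}

By Proposition \ref{Prop SGA}(i), the groups $\Pi_j$ define a tower of connected finite \'etale Galois covers $U_j\to M_\Lambda$ with groups $\Pi/\Pi_j$. Let $\WS_j$ be the normalization of $\Mbar_\Lambda$ in $U_j$, and put $\WS:=\WS_0$. These schemes are connected and finite over $\Mbar_\Lambda$, so they are projective over $\Lambda$.

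Let $z$ be a point of $\Mbar_\Lambda$ which lies on exactly the boundary components $D_1,\dots,D_r$. Let $O$ be the strict henselization of its local ring, and let $t_1,\dots,t_r\in O$ be equations of these components. By Proposition \ref{Prop SGA}(ii), the restriction of $U_j$ to $O[1/(t_1\cdots t_r)]$ is described by a homomorphism $\Z_\ell(1)^r\to\Pi/\Pi_j$.

The kernel of this homomorphism does not change if we replace $z$ by a generization in the same open stratum of the boundary stratification, because we may use the same $t_i$ there. The strata are smooth over $\Lambda$, so each of their connected components is irreducible and has complex points. Hence the kernel can be computed at a complex point, and by \eqref{Eq inertia} it equals $e\Z_\ell(1)^r$. Normalization commutes with strict henselization. It follows that $\WS_j\times_{\Mbar_\Lambda}\Spec O$ is a disjoint union of copies of
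\begin{equation}\label{Eq Kummer}
\Spec O[\tau_1,\dots,\tau_r]/(\tau_1^e-t_1,\dots,\tau_r^e-t_r).
\end{equation}

The $t_i$ are part of a system of \'etale coordinates over $\Lambda$. So $\WS_j$ is smooth over $\Lambda$, and its fibers are geometrically connected by Proposition \ref{Prop SGA}(iii). Since \eqref{Eq Kummer} does not depend on $j$, the finite morphism $\WS_j\to\WS$ is \'etale. Its degree is $d_j$.

The reduced preimage of $D_i$ in $\WS$ is given by $\tau_i=0$ in \eqref{Eq Kummer}. Thus the reduced preimage of every boundary component is smooth over $\Lambda$. We let $\ZS_1,\dots,\ZS_m$ be the connected components of all these preimages. They form a relative divisor with simple normal crossings. They have geometrically connected fibers, again by Proposition \ref{Prop SGA}(iii).

\step{3}{Show that $\WS_j\to\WS$ is trivial over $\ZS_i$.}

We first work over $\CC$. Let $D$ be the boundary component below $\ZS_i$. The part $Z_i^\circ$ of $\ZS_i(\CC)$ lying over $D^\circ$ is the complement of a divisor in a connected manifold, and so it is connected. Let $N_i$ be the connected component of the preimage of $N_D$ in $\WS(\CC)$ which contains $Z_i^\circ$, and put $N_i^*:=N_i\cap U_0(\CC)$.

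The set $N_i^*$ is the complement of a divisor in the connected manifold $N_i$. So it is connected, and $\pi_1(N_i^*)\to\pi_1(N_i)$ is surjective. As $N_i^*$ lies over $N_D^*$, the image of $\pi_1(N_i^*)$ in $\pi_1(U_0(\CC))=\Pi_0$ is contained in a conjugate of $H_D$. By \eqref{Eq boundary}, it is contained in $\Pi_j$. Hence the Galois covering $\WS_j(\CC)\to\WS(\CC)$ is trivial over $N_i^*$, therefore over $N_i$, and in particular over $Z_i^\circ$. Since $\pi_1(Z_i^\circ)\to\pi_1(\ZS_i(\CC))$ is surjective, the covering is trivial over $\ZS_i(\CC)$.

Now let $\ZS'$ be a connected component of $\ZS_i\times_{\WS}\WS_j$. It is smooth and projective over $\Lambda$, so $\ZS'(\CC)$ is connected by Proposition \ref{Prop SGA}(iii). By the previous paragraph, the finite \'etale morphism $\ZS'\to\ZS_i$ has degree one. Thus it is an isomorphism.

\step{4}{Choose the embedding.}

The pullback of the divisor from Proposition \ref{Prop moduli}(ii) under the finite morphism $\WS\to\Mbar_\Lambda$ is ample, and its support is $\bigcup_i\ZS_i$. Some multiple $\sum_ia_i\ZS_i$ of it is very ample. We embed $\WS$ by sections $x_0,\dots,x_N$ of the associated line bundle, taking for $x_0$ the canonical section. Base change along $\Lambda\to R$ completes the proof.
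\end{proof}

\subsection{Hyperplane sections close to the divisor have infinite fundamental group}
We keep the notation of Theorem \ref{Thm tower} and move the hyperplane $x_0=0$ slightly in the generic fiber. The next statement implies Theorem \ref{Intro surface}.

\begin{Thm}\label{Thm surface}
There is a smooth connected hyperplane section $X$ of $\WS_K$ with the following properties.
\begin{enumerate}
\item The schemes $C_i:=X\cap(\ZS_i)_K$ are smooth connected curves with good reduction. Their union $\Sigma$ is connected and has simple normal crossings, and the divisor of $x_0$ on $X$ is $\sum_ia_iC_i$.
\item The image of $\pi_1(\Sigma^{\an})\to\pi_1(\Xan)$ is infinite.
\end{enumerate}
\end{Thm}

\begin{proof}
By Bertini's theorem, there is a linear form $\tilde s$ over $\widetilde K$ whose hyperplane is transversal to the special fibers of all $\ZS_i$ and of all double intersections, and which misses the triple intersections. Fix $\lambda\in K$ with $0<|\lambda|<1$. If $s$ runs through the linear forms over $R$ which reduce to $\tilde s$, then $x_0+\lambda s$ runs through a translate of $(\lambda\mathfrak m)^{\oplus(N+1)}$. This is a Zariski dense set of linear forms over $K$. Using Bertini's theorem over $K$, we can choose $s$ such that
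\[
X:=\WS_K\cap\{x_0+\lambda s=0\}
\]
is a smooth surface. We will use several times that an effective ample divisor on a smooth connected projective variety of dimension at least two is connected \cite[III, Corollary 7.9]{Ha}. In particular, $X$ is connected.

Since $x_0$ vanishes on $\ZS_i$, the scheme $C_i$ is the generic fiber of $\mathcal C_i:=\ZS_i\cap\{s=0\}$. By the choice of $\tilde s$ and the Jacobian criterion, $\mathcal C_i$ is smooth of relative dimension one over $R$ along its special fiber. As it is projective over $R$, it is smooth everywhere. So $C_i$ is a smooth curve with good reduction. It is connected, being ample in $(\ZS_i)_K$. In the same way, the double intersections of the $\mathcal C_i$ are \'etale over $R$ and the triple intersections are empty. The divisor of $x_0$ on $X$ is the restriction of $\sum_ia_i\ZS_i$, which is $\sum_ia_iC_i$. It is very ample, so $\Sigma$ is connected. This proves (i).

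At every point of $\Xan$, the homogeneous coordinates satisfy
\[
|x_0|=|\lambda|\,|s|\leq|\lambda|\max_k|x_k|<\max_k|x_k| .
\]
Hence the reduction of the point lies in $\WS\cap\{x_0=0\}$, whose support is $\bigcup_i\ZS_i$. Put $X_j:=X\times_{\WS}\WS_j$. By Theorem \ref{Thm tower}(iii) and Lemma \ref{Lem covering}, the map $X_j^{\an}\to\Xan$ is a covering with $d_j$ sheets.

The surface $X_j$ is smooth. It is an ample divisor in the smooth connected threefold $(\WS_j)_K$, so it is connected. The preimage $\Sigma_j$ of $\Sigma$ is the support of an effective ample divisor on $X_j$, so it is connected as well. By Proposition \ref{Prop topology}(i), the space $\Sigma_j^{\an}$ is path connected. Therefore $\pi_1(\Sigma^{\an})$ acts transitively on a fiber of $X_j^{\an}\to\Xan$. This action factors through $\pi_1(\Xan)$, so the image in (ii) has at least $d_j$ elements. Since $d_j\to\infty$, it is infinite.
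\end{proof}

\section{Failure of convexity and of the Shafarevich morphism}

Let $X$ and $\Sigma$ be as in Theorem \ref{Thm surface}, and let $q\colon Y\to\Xan$ be the universal covering. We fix a connected component $\widetilde\Sigma$ of $q^{-1}(\Sigma^{\an})$. We show that it is an infinite chain of projective curves, and we deduce the corollaries from the introduction.

\begin{kor}\label{Kor chain}
The set $\widetilde\Sigma$ is an infinite chain of smooth projective curves, and every psh function on $Y$ is constant on $\widetilde\Sigma$. In particular, $Y$ has no psh exhaustion function.
\end{kor}

\begin{proof}
The map $\widetilde\Sigma\to\Sigma^{\an}$ is a covering. Its number of sheets is the order of the image of $\pi_1(\Sigma^{\an})$ in $\pi_1(\Xan)$, which is infinite. So $\widetilde\Sigma$ is a closed subset of $Y$ which is not compact.

By Proposition \ref{Prop topology}(ii), the spaces $C_i^{\an}$ are contractible. Hence $q^{-1}(C_i^{\an})$ is a disjoint union of copies of $C_i^{\an}$. Each copy is open and closed in the closed subset $q^{-1}(C_i^{\an})$ of $Y$, so the copies form a locally finite family of closed subspaces. Each of them is either contained in $\widetilde\Sigma$ or disjoint from it. As $\widetilde\Sigma$ is not compact, it contains infinitely many of them. Thus it is an infinite chain.

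Any two curves of this chain are joined by a finite sequence of curves of the chain in which consecutive members meet. Indeed, by local finiteness the union of the curves that can be reached from a given one is open and closed in $\widetilde\Sigma$. By Proposition \ref{Prop constant}, a psh function $f$ is constant on every curve of the chain, and hence on $\widetilde\Sigma$. Some sublevel set of $f$ then contains $\widetilde\Sigma$, so $f$ is not an exhaustion function.
\end{proof}

\begin{kor}\label{Kor functions}
Every analytic function on $Y$ is constant. In particular, $Y$ is not holomorphically convex.
\end{kor}

\begin{proof}
An analytic function $f$ on $Y$ is constant on every connected projective curve, and so on $\widetilde\Sigma$. After subtracting a constant, we may assume that it vanishes there. Suppose that $f\neq0$. As $Y$ is smooth and connected, $f$ has a finite order of vanishing $m_E\geq1$ along every curve $E$ of the chain. Put $a_E:=a_i$ if $E$ lies over $C_i$. Replacing $f$ by its power with exponent $a_1\cdots a_m$, we may assume that all quotients $m_E/a_E$ are positive integers. Let $\nu$ be their minimum, and let $E_0$ be a curve at which it is attained.

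In a neighborhood of $\widetilde\Sigma$, the divisor of the section $q^*x_0$ of $q^*\OS_X(1)$ is $\sum_Ea_EE$. So $f/(q^*x_0)^\nu$ is an analytic section of $q^*\OS_X(-\nu)$ on this neighborhood, and it does not vanish identically on $E_0$. But $q^*\OS_X(-\nu)$ has negative degree on the projective curve $E_0$. This contradiction shows that $f=0$.

It follows that the holomorphic hull of a point is the whole space $Y$, which is not compact.
\end{proof}

\begin{defn}\label{Def Sh}
In analogy with \cite{Ko}, we call a morphism $\psi$ from $X$ to a projective variety a \emph{Shafarevich morphism with respect to} $\pi_1(\Xan)$ if it has the following property. An irreducible closed subvariety $Z\subset X$ with normalization $Z'$ is mapped to a point if and only if $\pi_1((Z')^{\an})$ has finite image in $\pi_1(\Xan)$.
\end{defn}

\begin{kor}
The surface $X$ has no Shafarevich morphism with respect to $\pi_1(\Xan)$.
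\end{kor}

\begin{proof}
Such a morphism $\psi$ would contract every $C_i$, since $C_i^{\an}$ is contractible. The pullback of an ample line bundle under $\psi$ would then have degree zero on $\sum_ia_iC_i$, and so on every hyperplane section of $X$. Hyperplane sections are connected, so each of them would be mapped to a point. Any two closed points of $X$ lie on a common hyperplane section, and thus $\psi$ would be constant. Taking $Z=X$, we would conclude that $\pi_1(\Xan)$ is finite. This contradicts Theorem \ref{Thm surface}(ii).
\end{proof}

\begin{bem}
The conditions on $s$ in the proof of Theorem \ref{Thm surface} are open for the topology of $K$, so the examples are stable under small perturbations of the hyperplane. For $K=\CC_p$, we may choose $\lambda$ and the coefficients of $s$ algebraic over $\Q$, and then $X$ is defined over a number field. Infinite chains occur in every dimension $n\geq2$, as one sees from the curve $\Sigma\times\{\mathrm{pt}\}$ in $X\times\PB^{n-2}$. They cannot occur on a covering of a smooth curve.
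\end{bem}

\begin{bem}
The failure of plurisubharmonic convexity in our examples is caused by projective curves in $Y$. We do not know whether the universal covering of the analytification of a smooth projective surface has a psh exhaustion function whenever it contains no projective curve.
\end{bem}

\begin{thebibliography}{EKPR12}

\bibitem[Ber90]{Be90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Ber93]{Be93} V.~G. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, \emph{Publ. Math. IH\'ES} 78 (1993).

\bibitem[Ber99]{Be99} V.~G. Berkovich, Smooth $p$-adic analytic spaces are locally contractible, \emph{Invent. Math.} 137 (1999).

\bibitem[BK98]{BK} F.~Bogomolov and L.~Katzarkov, Complex projective surfaces and infinite groups, \emph{Geom. Funct. Anal.} 8 (1998).

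\bibitem[BL91]{BL} S.~Bosch and W.~L\"utkebohmert, Degenerating abelian varieties, \emph{Topology} 30 (1991).

\bibitem[CD12]{CLD} A.~Chambert-Loir and A.~Ducros, Formes diff\'erentielles r\'eelles et courants sur les espaces de Berkovich, arXiv:1204.6277v1, 2012.

\bibitem[EJ13]{EJ} M.~Ershov and A.~Jaikin-Zapirain, Groups of positive weighted deficiency and their applications, \emph{J. Reine Angew. Math.} 677 (2013).

\bibitem[Eys04]{Ey} P.~Eyssidieux, Sur la convexit\'e holomorphe des rev\^etements lin\'eaires r\'eductifs d'une vari\'et\'e projective alg\'ebrique complexe, \emph{Invent. Math.} 156 (2004).

\bibitem[EKPR12]{EKPR} P.~Eyssidieux, L.~Katzarkov, T.~Pantev and M.~Ramachandran, Linear Shafarevich conjecture, \emph{Ann. of Math.} (2) 176 (2012).

\bibitem[FN62]{FN} E.~Fadell and L.~Neuwirth, Configuration spaces, \emph{Math. Scand.} 10 (1962).

\bibitem[GHP88]{GHP} L.~Gerritzen, F.~Herrlich and M.~van der Put, Stable $n$-pointed trees of projective lines, \emph{Indag. Math.} 50 (1988).

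\bibitem[Gol64]{Go} E.~S. Golod, On nil-algebras and finitely approximable $p$-groups, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 28 (1964).

\bibitem[GS64]{GS} E.~S. Golod and I.~R. Shafarevich, On the class field tower, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 28 (1964).

\bibitem[GR25]{GR} W.~Gubler and J.~Rabinoff, Classically psh and pluriharmonic functions on Berkovich spaces, arXiv:2506.13548, 2025.

\bibitem[HMR21]{HMR} F.~Hajir, C.~Maire and R.~Ramakrishna, Cutting towers of number fields, \emph{Ann. Math. Qu\'e.} 45 (2021).

\bibitem[Har77]{Ha} R.~Hartshorne, \emph{Algebraic geometry}, Grad. Texts in Math. 52, Springer, 1977.

\bibitem[HL16]{HL} E.~Hrushovski and F.~Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192, Princeton Univ. Press, 2016.

\bibitem[Kat97]{Ka} L.~Katzarkov, Nilpotent groups and universal coverings of smooth projective varieties, \emph{J. Differential Geom.} 45 (1997).

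\bibitem[Kee92]{Ke} S.~Keel, Intersection theory of moduli space of stable $n$-pointed curves of genus zero, \emph{Trans. Amer. Math. Soc.} 330 (1992).

\bibitem[Knu83]{Kn} F.~F. Knudsen, The projectivity of the moduli space of stable curves, II and III, \emph{Math. Scand.} 52 (1983).

\bibitem[Kol93]{Ko} J.~Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties, \emph{Invent. Math.} 113 (1993).

\bibitem[Nor83]{No} M.~V. Nori, Zariski's conjecture and related problems, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 16 (1983).

\bibitem[Ope26]{OAI} OpenAI, A projective fourfold with large fundamental group and non-Stein universal cover, preprint, github.com/openai/math, October 2026.

\bibitem[SS91]{SS} P.~Schneider and U.~Stuhler, The cohomology of $p$-adic symmetric spaces, \emph{Invent. Math.} 105 (1991).

\bibitem[SGA1]{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, with two expos\'es by M.~Raynaud, Lecture Notes in Math. 224, Springer, 1971.

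\bibitem[Thu05]{Th} A.~Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne. Applications \`a la th\'eorie d'Arakelov}, thesis, Universit\'e de Rennes 1, 2005.

\bibitem[Vin65]{Vi} \`E.~B. Vinberg, On the theorem concerning the infinite-dimensionality of an associative algebra, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 29 (1965).

\bibitem[Wan19]{Wa} V.~Wanner, Comparison of two notions of subharmonicity on non-archimedean curves, \emph{Math. Z.} 293 (2019), arXiv:1801.04713.

\end{thebibliography}

\end{document}
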